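# Truthfulness and EF1 are incompatible for every number of agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge2$, no deterministic truthful mechanism allocates all items among $n$ additive agents and guarantees envy-freeness up to one item (EF1), once there are enough items. This holds for goods and for chores. It was previously known only for two agents, or under extra axioms on the mechanism. For goods, we also rule out every constant approximation of proportionality up to $k$ goods and of the maximin share, even if goods may be discarded. The proof combines a harmonic-sum argument with Ramsey's theorem and needs no characterization of truthful mechanisms. On the positive side, we give a truthful mechanism with disposal that guarantees an $\Omega(1/\log m)$ fraction of the maximin share for $m$ goods and fixed $n$. Its continuous version is a truthful cake-cutting mechanism that gives every agent positive value.

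## 1. Introduction

### Model

There are $n\ge2$ agents and a set $M=[m]$ of indivisible items. Each agent reports a nonnegative additive function: a valuation $v_i$ for goods, or a cost $c_i$ for chores. Write $\|u\|=\max_{j\in M}u(j)$ and $H_k=\sum_{t\le k}1/t$.

A *mechanism* maps the reports to disjoint bundles $A_1,\dots,A_n$, deterministically and without payments. It is *complete* if it always allocates every item. Mechanisms for chores are always required to be complete. A mechanism is *truthful* if no agent can ever obtain a strictly better bundle by misreporting.

For goods and $0<\beta\le1$, an allocation is:

- **$\beta$-EF$k$** if for all $i,j$ there is a set $R$ of at most $k$ goods with $v_i(A_i)\ge\beta v_i(A_j\setminus R)$;
- **$\beta$-PROP$k$** if for all $i$ there is a set $R$ of at most $k$ goods with $v_i(A_i\cup R)\ge\beta v_i(M)/n$;
- **$\beta$-MMS** if $v_i(A_i)\ge\beta\,\mathrm{MMS}_i$ for all $i$, where $\mathrm{MMS}_i$ is the maximum, over partitions of $M$ into $n$ bundles, of the smallest $v_i$-value of a bundle.

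We omit $\beta$ when it is $1$. For chores, EF$k$ requires $c_i(A_i\setminus R)\le c_i(A_j)$, and PROP$k$ requires $c_i(A_i\setminus R)\le c_i(M)/n$, for some $R$ with $|R|\le k$.

Round robin always finds a complete EF1 allocation, but it is not truthful. The question is whether any truthful mechanism can do this.

### Best previous results

**Two agents.** Amanatidis, Birmpas, Christodoulou and Markakis [2] characterized the complete truthful mechanisms for two agents. They deduced that EF1 is impossible for $m\ge5$ goods and that the best MMS ratio is $1/\lfloor m/2\rfloor$. Li et al. [3] transferred the characterization and the EF1 impossibility to two agents with chores.

**More agents, with extra axioms.** Babaioff and Manaker Morag [4] stress that [2] implies no impossibility for three agents, or even for two agents when goods may be discarded. They treat all $n$ for mechanisms that are also *neutral* (invariant under renaming goods) and *non-bossy* (no agent can change another's bundle without changing her own). In that class, complete EF1 is impossible for $m\ge n+2$, and the best MMS ratio is $1/\lfloor(m-n+2)/2\rfloor$, even with disposal. They leave the removal of either assumption open.

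**More agents, without extra axioms.** The strongest bounds we know of are constants, proved for the larger class of truthful-in-expectation mechanisms. For goods with disposal, Babaioff and Frosh [5] bound the MMS ratio by $2/3$ for $n=2$, by $6/7$ for $n=3$, and by $9/10$ for $n\ge4$. For chores and $n\ge3$, Lin et al. [6] prove a lower bound of $13/12$. None of these bounds excludes EF1.

### New results

Say that a mechanism for goods is *$(\alpha,K)$-fair to agent $i$* if at every profile
$$v_i(A_i)\ge\alpha\,v_i(M)-K\|v_i\|.$$

**Theorem 1 (goods).** For every $\alpha\in(0,1]$ and $K\ge0$ there is $m_0$ such that, for all $n\ge2$ and $m\ge m_0$, no truthful mechanism, complete or not, is $(\alpha,K)$-fair to two different agents. This remains true if a misreport is allowed to gain up to $K\|v_i\|$.

**Theorem 2 (chores).** For every $n\ge2$ and $K\ge0$, and all sufficiently large $m$, no truthful mechanism guarantees $c_i(A_i)\le c_i(M)/n+K\|c_i\|$ for all $i$.

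**Corollary 3.** Fix $n\ge2$, $k\ge1$ and $\beta\in(0,1]$. For all sufficiently large $m$:

1. no complete truthful mechanism for goods is EF1, or even $\beta$-EF$k$;
2. no truthful mechanism for goods is $\beta$-PROP$k$ or $\beta$-MMS, even with disposal;
3. no truthful mechanism for chores is EF$k$ or PROP$k$.

*Proof.* For a complete allocation, averaging the $\beta$-EF$k$ inequalities over $j$ gives $(\beta/n,k)$-fairness. The $\beta$-PROP$k$ condition gives this directly.

Adding goods one at a time to the least valuable of $n$ bundles keeps all bundle values within $\|v_i\|$ of each other. Hence $\mathrm{MMS}_i\ge v_i(M)/n-\|v_i\|$, and $\beta$-MMS implies $(\beta/n,1)$-fairness.

For chores, both PROP$k$ and (by averaging) EF$k$ imply the inequality in Theorem 2 with $K=k$. ∎

Determinism is essential: truthful-in-expectation mechanisms achieve EF1 for two agents [7] and $1/6$-MMS for all $n$ [8].

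Corollary 3 removes both assumptions from the qualitative impossibilities of [4]. Their quantitative $O(1/m)$ bound, however, is false without non-bossiness.

**Theorem 4.** With disposal, there is a truthful polynomial-time $\frac{2}{4^nH_m}$-MMS mechanism for goods. It is neutral on valuations without ties.

Bu, Song and Tao [9] proved that truthful proportional cake cutting is impossible for two agents. They asked whether a truthful mechanism can at least give every agent positive value. We answer this positively in their general model, where cake may be left unallocated.

**Theorem 5.** For any $n\ge2$ agents with piecewise-constant densities on $[0,1]$, there is a deterministic truthful mechanism that gives positive value to every agent whose valuation is nonzero. An agent with total value $1$ and density at most $\Delta$ receives value at least $1/(4^n\ln(2\Delta))$.

### Method and credit

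One step of our proof is related to the $1/H_n$ bound of Amanatidis, Birmpas and Markakis [1] for ordinal MMS algorithms. Their idea is that an outcome fixed before an agent's values are known must serve her at every scale of her ranking. These demands add up to a harmonic sum that exceeds the supply.

Our argument concerns *menus*. The menu of bundles that an agent can obtain is also fixed before her values are known. A harmonic sum shows that two agents' menus must both be generous at a common scale. We then interlock their valuations so that both must receive the same item.

Using Ramsey's theorem to make a procedure order-invariant is a classical device; see Yao [10]. Forcing an agent to take a "strongly desired" set comes from [2], and [4] uses lexicographic preferences for this purpose. Our mechanisms build on the quota-picking mechanisms of [1].

The only external result we use is the finite Ramsey theorem [11]. For all $k,h,c$ and sufficiently large $m$, every $c$-colouring of the $k$-subsets of $[m]$ has an $h$-element subset whose $k$-subsets all have the same colour.

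## 2. A short proof for goods

This section proves Theorem 1 for exactly truthful mechanisms. That already gives parts 1 and 2 of Corollary 3.

**Definition.** A family $\mathcal F$ of subsets of a finite set $E$ is *$(\alpha,K)$-rich* if it is closed under taking subsets and, for every $u\in[0,1]^E$, some $S\in\mathcal F$ satisfies $u(S)\ge\alpha u(E)-K$.

If $\mathcal F$ is rich and $P\subseteq E$, then $\{S\in\mathcal F:S\subseteq P\}$ is rich on $P$. To see this, extend $u$ by zero and intersect the resulting set with $P$.

Suppose a truthful mechanism is $(\alpha,K)$-fair to agents 1 and 2. Fix all other reports, and write $v,w$ for the reports of these two agents. Define their menus by
$$F(w)=\{S:S\subseteq A_1(v',w)\text{ for some }v'\},\qquad G(v)=\{T:T\subseteq A_2(v,w')\text{ for some }w'\}.\tag{1}$$
Fairness makes every menu $(\alpha,K)$-rich. Truthfulness says that each agent receives a most valuable set in her menu.

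**Step 1: make the menus order-invariant.** Choose $k$ with $H_k\ge2(K+1)/\alpha$. For a $k$-set $P\subseteq M$, let $\varphi_P:[k]\to P$ be the increasing bijection and $\psi_P:[k]\to P$ the decreasing one. Define valuations that vanish outside $P$ by
$$w_P(\varphi_P(t))=2^{-t},\qquad v_P(\psi_P(t))=2^{-t}.$$
Colour $P$ by the pair of families
$$\Big(\{I:\varphi_P(I)\in F(w_P)\},\ \{J:\psi_P(J)\in G(v_P)\}\Big).\tag{2}$$
The number of colours depends only on $k$. So for large $m$ there is a set $M^*$ of $2k-1$ goods whose $k$-subsets all have the same colour $(\mathcal I,\mathcal J)$. Both $\mathcal I$ and $\mathcal J$ are $(\alpha,K)$-rich on $[k]$.

**Step 2: find a common scale.** Call $t\in[k]$ *good for $\mathcal I$* if some $I\in\mathcal I$ has $\min I=|I|=t$. Let $B$ be the set of indices that are not good. Put $u(t)=1/t$ on $B$ and $u(t)=0$ elsewhere.

A nonempty member of $\mathcal I$ contained in $B$, with minimum $t$, has fewer than $t$ elements. Otherwise a subset of it would make $t$ good. Its $u$-value is therefore less than $1$. Richness gives $\alpha u(B)-K<1$, so
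$$\sum_{t\in B}\frac1t<\frac{K+1}{\alpha}\le\frac{H_k}{2}.$$
The same holds for $\mathcal J$. Hence some $t$ is good for both families. Fix witnesses $I\in\mathcal I$ and $J\in\mathcal J$.

**Step 3: interlock the valuations.** Let $z$ be the middle element of $M^*$. Define an increasing map $\varphi$ and a decreasing map $\psi$ from $[k]$ to $M^*$ as follows.

- Set $\varphi(t)=\psi(t)=z$.
- Choose $\varphi(t+1)<\dots<\varphi(k)$ to the right of $z$, and $\psi(t+1)>\dots>\psi(k)$ to its left.
- Let $\varphi(1)<\dots<\varphi(t-1)$ be the $t-1$ points of $\psi(J\setminus\{t\})$. They lie to the left of $z$.
- Let $\psi(1)>\dots>\psi(t-1)$ be the $t-1$ points of $\varphi(I\setminus\{t\})$. They lie to the right of $z$.

Put $w=w_{\varphi([k])}$ and $v=v_{\psi([k])}$. By Step 1,
$$\psi([t])=\varphi(I)\in F(w),\qquad \varphi([t])=\psi(J)\in G(v).$$
A bundle that omits $z$ has $v$-value at most $v(M)-2^{-t}$. This is less than $v(\psi([t]))$, because $\sum_{h=t+1}^k2^{-h}<2^{-t}$. So agent 1 receives $z$ at the profile $(v,w)$. By the same argument agent 2 receives $z$, a contradiction. ∎

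## 3. A robust collision theorem

For chores we need a version in which the agents optimize only up to an additive error. We therefore make them compete for many items at once.

**Theorem 6.** For every $\alpha\in(0,1]$ and $K\ge0$, the following holds whenever $M$ is sufficiently large. Suppose $(\alpha,K)$-rich families $F(w)$ and $G(v)$ on $M$ are given for all $v,w\in[0,1]^M$. Then there exist $v,w\in[0,1]^M$ such that any sets $X,Y\subseteq M$ with
$$v(X)\ge\max_{S\in F(w)}v(S)-K,\qquad w(Y)\ge\max_{T\in G(v)}w(T)-K\tag{3}$$
intersect.

Applying this to the menus (1), with $X=A_1(v,w)$ and $Y=A_2(v,w)$, proves Theorem 1 in full.

### The template

We replace the ordered set $[k]$ of Section 2 by an ordered forest.

Let $\delta=\alpha/4$. Choose a positive integer $D$ such that $L=D^2$ satisfies
$$\delta L>2D+K+1.\tag{4}$$
Choose positive numbers $W_L,W_{L-1},\dots,W_1$, in this order, with
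$$\frac{\delta W_\ell}{2}>K+\sum_{h>\ell}W_h.\tag{5}$$
Take an integer $N_1\ge W_1$, and define recursively
$$s_\ell=N_1+\dots+N_\ell,\qquad N_{\ell+1}=Ls_\ell N_\ell.$$

The template $\Omega$ is a disjoint union of *layers* $\Omega_1,\dots,\Omega_L$ with $|\Omega_\ell|=N_\ell$. Group the layers into $D$ *blocks* of $D$ consecutive layers each, numbered in increasing order of their layers. Make each block a forest whose roots are the nodes of its first layer: if $\ell$ is not the last layer of its block, every node of $\Omega_\ell$ has $Ls_\ell$ children in $\Omega_{\ell+1}$.

Order $\Omega$ linearly. List the blocks in decreasing order of their numbers, and list each block tree by tree in preorder. Then:

- **(O1)** Every node of a higher-numbered block precedes every node of a lower-numbered block.
- **(O2)** The proper descendants of a node form an interval immediately after it.

Give $x\in\Omega_\ell$ the value $\omega(x)=W_\ell/N_\ell\le1$.

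Call layer $\ell$ *good* for a family $\mathcal I\subseteq2^\Omega$ if some $I\in\mathcal I$ satisfies both of the following.

- **(a)** At least $\delta N_\ell$ nodes of $I\cap\Omega_\ell$ each have at least $s_\ell$ proper descendants in $I$.
- **(b)** $I$ contains at least $s_\ell$ nodes from blocks numbered higher than the block of $\ell$.

**Lemma 7.** If $\mathcal I$ is $(\alpha,K)$-rich on $\Omega$, then more than $L/2$ layers are good for it.

*Proof.* Suppose at least $L/2$ layers are not good. Give $x\in\Omega_\ell$ the mass $\mu(x)=1/N_\ell$, so that every layer has mass $1$. By richness, some $I\in\mathcal I$ lies entirely in layers that are not good and has $\mu(I)\ge2\delta L-K$.

Call $x\in I\cap\Omega_\ell$ *fertile* if it has at least $s_\ell$ proper descendants in $I$, and *barren* otherwise. We bound the mass of the barren nodes in two parts.

The barren nodes with no barren proper ancestor form an antichain. The mass of a node equals the total mass of the leaves of its subtree, and the leaves of each block have total mass $1$. So this antichain has mass at most $D$.

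Every other barren node is a proper descendant, in $I$, of a barren node. These nodes have total mass at most
$$\sum_{\ell<L}\frac{N_\ell s_\ell}{N_{\ell+1}}<1.$$

The fertile nodes therefore have mass at least $2\delta L-K-D-1$. Call a layer *heavy* if its fertile nodes have mass at least $\delta$. The other layers contribute at most $\delta L$ in total, and each heavy layer contributes at most $1$. By (4), the number of heavy layers is at least $\delta L-K-D-1>D$.

Hence there are heavy layers $\ell<h$ in different blocks. Layer $\ell$ satisfies (a). It also satisfies (b), since
$$|I\cap\Omega_h|\ge\delta N_h\ge\delta Ls_\ell\ge s_\ell.$$
So $I$ meets the good layer $\ell$, a contradiction. ∎

### Proof of Theorem 6

**Order invariance.** For $P\subseteq M$ with $|P|=|\Omega|$, let $\varphi_P,\psi_P:\Omega\to P$ be the increasing and decreasing bijections. Put $w_P=\omega\circ\varphi_P^{-1}$ and $v_P=\omega\circ\psi_P^{-1}$, extended by zero outside $P$. Colour $P$ by (2), where now $I,J\subseteq\Omega$.

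For large $M$, Ramsey's theorem gives a set $M^*$ of size $2|\Omega|$ on which the colour is a constant $(\mathcal I,\mathcal J)$. Both families are rich. By Lemma 7, some layer $\ell$ is good for both, with witnesses $I\in\mathcal I$ and $J\in\mathcal J$. Put
$$\Pi=\Omega_1\cup\dots\cup\Omega_\ell,\qquad s=s_\ell=|\Pi|,\qquad r=\lceil\delta N_\ell\rceil.$$
Choose nodes $x_1<\dots<x_r$ witnessing (a) for $I$, and nodes $y_1>\dots>y_r$ witnessing (a) for $J$.

**Interlocking.** We first work on the real line. Choose points $z_1,\dots,z_r$ and $s$-element sets $Z_0,\dots,Z_r,Z'_1,\dots,Z'_{r+1}$ arranged as
$$Z_0<Z'_1<z_1<Z_1<Z'_2<z_2<\dots<Z'_r<z_r<Z_r<Z'_{r+1}.$$
Define a partial map $\varphi:\Omega\to\mathbb R$, increasing within each of the following groups.

- Send $s$ nodes of $I$ given by (b) **onto** $Z_0$.
- For each $a\in[r]$, send $x_a$ to $z_a$, and send $s$ of its proper descendants in $I$ **onto** $Z_a$.
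- The nodes $x_1,\dots,x_r$ cut the rest of $\Pi$ into $r+1$ consecutive groups, possibly empty. Send these groups, in order, **into** $Z'_1,\dots,Z'_{r+1}$.

The last step is possible because $|\Pi|=s$. By (O1), the nodes sent to $Z_0$ precede all of $\Pi$. The proper descendants of $x_a$ lie outside $\Pi$, and by (O2) they lie after $x_a$ and before any later node of $\Pi$. So the partial map is strictly increasing. Extend it to a strictly increasing map on all of $\Omega$.

Construct a strictly decreasing map $\psi$ by the mirror-image rule.

- Send $s$ nodes of $J$ given by (b) onto $Z'_{r+1}$.
- Send $y_a$ to $z_a$, and send $s$ of its proper descendants in $J$ onto $Z'_a$.
- Send the $r+1$ groups into which the $y_a$ cut the rest of $\Pi$, in order, into $Z_r,\dots,Z_0$. Then extend to all of $\Omega$.

With $R=\{z_1,\dots,z_r\}$, we have
$$\psi(\Pi)\subseteq R\cup\bigcup_aZ_a\subseteq\varphi(I),\qquad \varphi(\Pi)\subseteq R\cup\bigcup_aZ'_a\subseteq\psi(J).\tag{6}$$
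The two images together contain at most $2|\Omega|$ points. After composing both maps with one increasing injection, we may assume that they take values in $M^*$.

**The collision.** Let $w=w_{\varphi(\Omega)}$ and $v=v_{\psi(\Omega)}$. By (6) and the choice of $M^*$, we have $\psi(\Pi)\in F(w)$ and $\varphi(\Pi)\in G(v)$. Every item of $R$ is worth $W_\ell/N_\ell$ under both $v$ and $w$.

If $X$ omits at least half of $R$, then (5) gives
$$v(X)\le v(M)-\frac{\delta W_\ell}{2}<v(M)-\sum_{h>\ell}W_h-K=v(\psi(\Pi))-K,$$
contrary to (3). So $X$ contains more than half of $R$. The same holds for $Y$, and hence $X\cap Y\ne\emptyset$. ∎

## 4. Chores: proof of Theorem 2

With two agents, swapping bundles turns chores into goods. With more agents we need a different reduction. We treat a discount on a chore as a value, and the size of a bundle as a price.

Suppose a mechanism as in Theorem 2 exists. We may assume $K\ge1$. Let agents $3,\dots,n$ report cost $1$ for every chore. Let agents 1 and 2 report costs $1-v(j)$ and $1-w(j)$, where $v,w\in[0,1]^M$. Define
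$$p_i(v,w)=|A_i(v,w)|-m/n.$$
Agent 1's cost is $m/n-\big(v(A_1)-p_1\big)$. Truthfulness and fairness therefore give, for all $v,v',w$,
$$v(A_1(v,w))-p_1(v,w)\ge v(A_1(v',w))-p_1(v',w),\tag{T}$$
$$v(A_1(v,w))-p_1(v,w)\ge v(M)/n-K.\tag{P}$$
The symmetric inequalities hold for agent 2. Every other agent receives at most $m/n+K$ chores, and all chores are allocated. Hence
$$p_1(v,w)+p_2(v,w)\ge-nK.\tag{B}$$

Define $g(C)=2n\big(C+(n+1)K\big)+K$.

**Lemma 8.** Let $C\ge0$, and suppose $w$ satisfies $p_2(0,w)\le C$. Then:

1. $p_1(v,w)\ge-C-nK$ for every $v\in[0,1]^M$;
2. for every $u\in[0,1]^M$, some $v\in[0,1]^M$ satisfies $p_1(v,w)\le g(C)$ and $u(A_1(v,w))\ge u(M)/(2n)-g(C)$.

The same holds with the two agents exchanged.

*Proof.* Inequality (T), with true discount $0$, gives $p_1(v,w)\ge p_1(0,w)$. By (B), this is at least $-C-nK$. This proves part 1.

For part 2, let $\lambda=2n(C+(n+1)K)$. If $u(M)\le\lambda$, take $v=0$. Then $p_1\le K$ by (P), and the required lower bound on $u(A_1)$ is negative.

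Otherwise take $v=\lambda u/u(M)\in[0,1]^M$. By (P) and part 1,
$$v(A_1)\ge\frac{\lambda}{n}-K-C-nK=\frac{\lambda}{2n}.$$
Thus $u(A_1)\ge u(M)/(2n)$. Also (P) gives $p_1\le v(A_1)+K\le\lambda+K=g(C)$. ∎

Put $C_1=g(K)$ and $C_2=g(C_1)$. These constants do not depend on $m$.

**A large set on which the lemma applies.** By (P), both prices at $(0,0)$ are at most $K$. By (B), the set $S_1=A_1(0,0)$ has at least $m/n-(n+1)K$ elements.

Apply Lemma 8 with the agents exchanged, against $v=0$, with $C=K$ and $u=\mathbf 1_{S_1}$. We obtain $w_0$ with $p_2(0,w_0)\le C_1$ such that
$$U=S_1\cap A_2(0,w_0)\quad\text{satisfies}\quad |U|\ge\frac{|S_1|}{2n}-C_1.$$
In particular, $|U|\to\infty$ as $m\to\infty$.

Let $v,w\in[0,1]^M$ be supported on $U$. Against $0$, agent 2 can obtain all of $U$ at price at most $C_1$ by reporting $w_0$. No bundle has $w$-value above $w(U)$, so (T) gives $p_2(0,w)\le C_1$. Likewise, against $0$, agent 1 can obtain all of $U$ at price at most $K$ by reporting $0$. So $p_1(v,0)\le K\le C_1$. Lemma 8 thus applies, with $C=C_1$, to every such $w$ and every such $v$.

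**Applying the collision theorem.** For $w$ supported on $U$, define
$$F(w)=\{S\subseteq U:\ S\subseteq A_1(v',w)\text{ for some }v'\in[0,1]^M\text{ with }p_1(v',w)\le C_2\}.$$
Define $G(v)$ symmetrically. By part 2 of Lemma 8, these families are $(1/(2n),C_2)$-rich on $U$.

For $v,w$ supported on $U$ and $S\in F(w)$, inequality (T) and part 1 of Lemma 8 give
$$v(A_1(v,w)\cap U)\ge v(S)-C_2+p_1(v,w)\ge v(S)-2C_2.$$
The same bound holds for agent 2.

For large $m$, apply Theorem 6 on the ground set $U$, with parameters $1/(2n)$ and $2C_2$. It yields a profile at which $A_1$ and $A_2$ intersect, a contradiction. ∎

## 5. Truthful mechanisms that separate scales

The collision in Section 2 needs a scale at which both menus are generous. We now assign different scales to different agents and let each agent use only one of hers.

### Proof of Theorem 4

Let $T_i(r)$ be agent $i$'s $r$ most valuable goods, with ties broken by index and $T_i(r)=M$ for $r\ge m$. The *levels* are $k=1,\dots,\max\{n,1+\lfloor\log_2m\rfloor\}$. Level $k$ is owned by the agent $o(k)\in[n]$ congruent to $k$ modulo $n$.

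Each level has a blocked set $B_k$ and a quota $q_k$. Its *option* $O_k$ consists of its owner's $q_k$ highest-ranked goods outside $B_k$, or all goods outside $B_k$ if fewer remain.

For $k\le n$, set $B_k=O_1\cup\dots\cup O_{k-1}$ and $q_k=1$. For $k>n$, set
$$B_k=\bigcup_{j=k-n+1}^{k-1}T_{o(j)}(2^{j-1}),\qquad q_k=2^{k-n}.\tag{7}$$
Each agent receives her most valuable option among the levels she owns, with ties going to the highest level. All other goods are discarded. This takes polynomial time, and it is neutral when there are no ties.

**Disjointness.** For $k>n$ we have $|B_k|\le2^{k-1}-2^{k-n}$. For $k\le n$ we have $|B_k|\le k-1$. In both cases $|B_k|+q_k\le2^{k-1}$, so
$$O_k\subseteq T_{o(k)}(2^{k-1}).\tag{8}$$
Let $j<k$ be levels with different owners. If $k\le n$, then $O_j\subseteq B_k$ by definition. Otherwise $o(j)$ owns a level $j'\in[k-n+1,k-1]$, and $j'\ge j$. By (8),
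$$O_j\subseteq T_{o(j)}(2^{j'-1})\subseteq B_k.$$
In either case $O_j\cap O_k=\emptyset$.

**Truthfulness.** The set $B_k$ does not depend on the report of $o(k)$. So agent $i$'s report does not affect the family
$$\{S:\ S\cap B_k=\emptyset\text{ and }|S|\le q_k\text{ for some level }k\text{ that she owns}\}.$$
Every report gives her a member of this family, and the truthful report gives her a most valuable member.

**Value.** If $m<n$, then $\mathrm{MMS}_i=0$. Otherwise let $a_1\ge\dots\ge a_m$ be agent $i$'s item values, and let $V$ be the value she receives. We claim that
$$a_t\le2^{2n-1}V/t\qquad(n\le t\le m).\tag{9}$$
Level $i$ gives $V\ge a_i\ge a_n$, which proves (9) for $t<2^{2n-1}$. For $t\ge2^{2n-1}$, she owns a level $k>n$ with $2^{k-1}\le t<2^{k+n-1}$. Since $2^{k-1}\le m$, this option has exactly $2^{k-n}$ goods. By (8), each is worth at least $a_t$. Thus $V\ge2^{k-n}a_t\ge2^{1-2n}ta_t$, proving (9).

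In any partition into $n$ bundles, some bundle avoids her top $n-1$ goods. Therefore
$$\mathrm{MMS}_i\le\sum_{t=n}^m a_t\le2^{2n-1}H_mV.\qquad∎$$

### Proof of Theorem 5

Each agent orders the cake by decreasing density, breaking ties from left to right. Let $T_i(r)$ be the initial part of length $r$ in this order. We ignore endpoints and take all pieces to be finite unions of half-open intervals.

Use all integers $k\le1$ as levels, with owners as before. Define $B_k$ and $q_k$ by (7) at every level. The option $O_k$ is the first part of length $q_k$ outside $B_k$ in its owner's order. Since $B_k$ has length at most $2^{k-1}-q_k$, the option exists and (8) holds.

Densities are bounded, so the value of $O_k$ tends to $0$ as $k\to-\infty$. Each agent therefore has a most valuable option. Give her the one of highest level. The proofs of disjointness and truthfulness are the same as above, with length in place of cardinality.

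Let $f^*$ be the nonincreasing rearrangement of an agent's density, and let $V$ be the value she receives. For each $t\in(0,1]$, she owns a level $k\le1$ with $2^{k-1}\le t<2^{k+n-1}$. By (8),
$$V\ge2^{k-n}f^*(t)\ge2^{1-2n}\,t\,f^*(t).$$
So $V>0$ unless her valuation is zero. If her total value is $1$ and $f^*\le\Delta$, then
$$1=\int_0^1f^*(t)\,dt\le\frac12+\int_{1/(2\Delta)}^1\frac{2^{2n-1}V}{t}\,dt=\frac12+2^{2n-1}V\ln(2\Delta).$$
This gives $V\ge1/(4^n\ln(2\Delta))$. ∎

## 6. What remains open

The thresholds on $m$ in Theorems 1 and 2 are hypergraph Ramsey numbers. We do not determine the smallest $m$ at which truthful EF1 fails for $n\ge3$.

For fixed $n$ and with disposal, the optimal truthful MMS ratio for goods tends to zero and is $\Omega(1/\log m)$. Its exact rate is open.

The mechanisms of Theorems 4 and 5 rely on disposal. Our results also do not decide whether truthful cake cutting admits a constant-factor approximation of proportionality.
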